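\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tin}{\mathrm{in}}
\newcommand{\tout}{\mathrm{out}}

\title[Arnold diffusion in magnetic traps]{Arnold diffusion and loss of confinement\\ for slow particles in magnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An axisymmetric toroidal magnetic field confines all sufficiently slow charged particles forever. We prove that generic perturbations destroy this property. For a generic $C^\infty$ divergence-free field close to that of a tokamak, or of an ideally optimized stellarator, the Newton--Lorentz equation $\ddot x=\dot x\times B(x)$ has solutions of arbitrarily small speed that go from any open subset of the confining shell to any other. In each class $C^k$ we construct arbitrarily small perturbations for which this happens at every small speed $\eps$, within a time polynomial in $1/\eps$.
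\end{abstract}

\maketitle

\section{Introduction}

This paper asks whether magnetic confinement can be both permanent and robust. A particle of unit mass and charge in a divergence-free field $B$ on $\R^3$ moves according to
\begin{equation}\label{eq:NL}
 \ddot x=\dot x\times B(x).
\end{equation}
The speed $\eps=|\dot x|$ is constant, and the regime relevant to confinement is $\eps\to0$, in which the Larmor radius is small. Suppose that $B$ is axisymmetric and that the level sets of its poloidal flux are nested tori, as in an ideal tokamak. Conservation of angular momentum then keeps each slow particle within distance $O(\eps)$ of one torus for all time \cite{IPW}. A shell of such tori is thus a \emph{barrier}: no particle below some speed threshold ever crosses it. Enciso and Peralta-Salas \cite{EP} recently used a sequence of these barriers to produce a smooth field with a Lyapunov stable equilibrium.

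Perturbation theory does not decide whether a barrier survives a small loss of symmetry. Under the usual twist conditions, KAM tori still block the field lines, and they still block the guiding-center motion, which has two degrees of freedom. The magnetic moment, on which the guiding-center reduction rests, is conserved to all orders in $\eps$. However, \eqref{eq:NL} has three degrees of freedom, and since the work of Arnold \cite{A63,A64} and Chirikov \cite{Ch} it has been expected that a trap without symmetry leaks by Arnold diffusion. We prove this for generic smooth fields.

The only structure we need is a family of closed curves on which the field strength is maximal along the field lines. We write $f:=|B|$.

\begin{definition*}
Let $B$ be a divergence-free $C^2$ field on $\R^3$ and let $J\subset(0,\infty)$ be a compact interval. A \emph{ridge} over $J$ is a compact annulus $S$, near which $B$ is smooth and nonzero, with the following properties.
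\begin{enumerate}
\item[(R1)] $B\cdot\nabla f=0$ and $(B\cdot\nabla)^2f<0$ on $S$.
\item[(R2)] The \emph{height} $f|_S$ is a submersion onto an interval that contains $J$ in its interior, and its level sets $\gamma_h$ are circles.
\item[(R3)] For $h\in J$ and $y\in\gamma_h$, the forward field line through $y$ returns to $S$, and its first return $P(y)$ is an interior point. On the open arc from $y$ to $P(y)$ one has $f<\max\{f(y),f(P(y))\}$. The loop $P|_{\gamma_h}$ is homotopic to $\gamma_h$ in $S$.
\end{enumerate}
The \emph{region} $\mathcal T$ of the ridge is the union of those open arcs whose two endpoints have heights in the interior of $J$.
\end{definition*}

Having a ridge is an open condition. Let $\mathscr B$ be the Fr\'echet space of $C^\infty$ divergence-free fields on $\R^3$, with the topology of $C^\infty$ convergence on compact sets. Our main result says that, generically, there is no barrier inside the region of a ridge.

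\begin{theorem}\label{thm:generic}
There is a residual set $\mathscr G\subset\mathscr B$ with the following property. Suppose that $B\in\mathscr G$ has a ridge, and let $U_0,U_1$ be open sets that meet its region. Then there is a sequence $\eta_j\to0$ such that, for every $\eps\in\bigcup_j[e^{-1/\eta_j},\eta_j]$, some solution of \eqref{eq:NL} with speed $\eps$ goes from $U_0$ to $U_1$.
\end{theorem}

This applies near the standard confining configurations.

\begin{corollary}\label{cor:tokamak}
Let $B_0\in\mathscr B$ be nonzero on a shell foliated by invariant tori $\{\psi=t\}$, $0\le t\le1$, with $\nabla\psi\neq0$. Assume that on each torus $|B_0|$ attains its maximum $h(t)$ exactly on one closed curve, to which every field line of that torus returns in both directions. Assume also that $(B_0\cdot\nabla)^2|B_0|<0$ on these curves and that $h'\neq0$. Given $0<t_1<t_2<1$, for a generic $B$ in a neighborhood of $B_0$, any two nonempty open subsets of $\{t_1<\psi<t_2\}$ are joined by solutions of \eqref{eq:NL} with arbitrarily small speed.
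\end{corollary}

In a tokamak the curves of maxima are the circles on the inner side of the tori. The barriers of \cite{EP} are also covered: there $|B_0|^2=4+r^2(1+r\cos\varphi)^{-2}$, where $r$ labels the tori and $\varphi$ is the poloidal angle. A closed curve of maxima on each torus is likewise a basic feature of quasisymmetric and omnigenous fields \cite{BKM,CS}, on which optimized stellarators are modeled. No assumption is made on the rotational transform or on the shear.

We deduce Theorem~\ref{thm:generic} from a result in finite regularity, which covers all small speeds and bounds the time.

\begin{theorem}\label{thm:Ck}
Let $B_0\in\mathscr B$ have a ridge over $J$ and let $k\ge2$. There are divergence-free $C^k$ fields $B$, with $B-B_0$ compactly supported and arbitrarily small in $C^k$, that have the following property. If $U_0,U_1$ are open sets meeting the region of the perturbed ridge, then for every sufficiently small $\eps>0$ some solution of \eqref{eq:NL} with speed $\eps$ goes from $U_0$ to $U_1$ in time at most $\eps^{-3k-6}$.
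\end{theorem}

The mechanism is the following. A particle on the ridge with velocity nearly perpendicular to $B$ is in unstable balance along the field. It can wait there for a very long time, drifting around a circle $\gamma_h$ whose height is fixed by its magnetic moment. When released it slides along a field line, and for certain release points it lands on the ridge again. We perturb the field so that a derivative of order $k+1$ jumps across some small pieces of planes met by these excursions. Each crossing changes the magnetic moment by an amount of order $\eps^{k+1}$, whose sign depends on the phase of gyration. That phase can be adjusted during the wait. About $\eps^{-k-1}$ excursions then carry the particle across the ridge. The wait is analyzed in Section~\ref{sec:ridge}, the field is built in Section~\ref{sec:field}, and the excursions are joined in Section~\ref{sec:orbits}.

Arnold \cite{A63} proved perpetual adiabatic invariance in axisymmetric traps. Without symmetry, there are confinement estimates for long but finite times \cite{BS,BG}, and for all time when the field blows up at the boundary \cite{Ma}. The closest instability theorem we know is due to Luque and Peralta-Salas \cite{LP}. They obtain Arnold diffusion in ABC fields with two small coefficients, a regime in which the small parameter is not the speed. General results on diffusion along normally hyperbolic cylinders include \cite{Tr,GT,GLS}. They do not apply directly here, since our perturbations must be magnetic fields and the limit $\eps\to0$ is singular, with three time scales.

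Several ingredients come from earlier work. The surface of maxima of $|B|$ and its hyperbolic role in guiding-center motion were studied by Burby, MacKay and Naik \cite{BMN}. Kulsrud \cite{Ku} observed, for the harmonic oscillator, that a jump in a high derivative changes an adiabatic invariant at the corresponding order. Our gluing argument is a version of the method of windows \cite{Ea,GL}.

Our results concern existence of diffusing orbits and give no loss rate. We do not treat analytic or curl-free perturbations, nor do we impose force balance. We also leave open whether a generic $C^\infty$ field leaks at \emph{all} small speeds.

\section{Slow particles near a ridge}\label{sec:ridge}

Throughout, $c$ and $C$ are positive constants independent of $\eps$. In the time $s=\eps t$, equation \eqref{eq:NL} becomes
\begin{equation}\label{eq:slow}
 x'=v,\qquad \eps v'=v\times B(x),\qquad |v|=1.
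\end{equation}
Set $b:=B/f$ and $w:=v\cdot b$. The vector field $R:=(v\times b)\cdot\partial_v$ rotates $v$ about $b$, and objects invariant under this rotation are called \emph{gyro-invariant}. The \emph{gyrophase} $\phi$ is the angle of this rotation, measured from some unit field orthogonal to $b$, so that $R\phi=1$. The vector field of \eqref{eq:slow} is $\eps^{-1}X_0+X_1$, where $X_0:=fR$ and $X_1:=v\cdot\partial_x$. Its average defines the \emph{limit system}
\begin{equation}\label{eq:limit}
 x'=wb,\qquad w'=-\tfrac12(1-w^2)\,b\cdot\nabla\log f.
\end{equation}
This system preserves the normalized magnetic moment $I_0:=(1-w^2)/f$. A solution with $I_0=1/h$ advances along a field line for as long as $f<h$.

The next lemma is classical guiding-center theory, in the form given to it by Kruskal \cite{Kr}. Since we need the structure of the coefficients, a proof is included in Appendix~\ref{sec:app}.

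\begin{lemma}\label{lem:gc}
The following statements hold uniformly over compact sets where $B\neq0$.
\begin{enumerate}
\item[(i)] If $B\in C^2$, then on bounded intervals of $s$ the pair $(x,w)$ stays $O(\eps)$-close to the solution of \eqref{eq:limit} with the same initial data.
\item[(ii)] If $B$ is smooth, there are functions $I_1,I_2,\dots$ of $(x,v)$ such that
\begin{equation}\label{eq:rec}
 X_0I_{m+1}+X_1I_m=0\qquad(m\ge0).
\end{equation}
Each $I_m$ is given by a rotation-invariant formula, the same for all fields. It is a polynomial in the derivatives of $B$ at $x$, with $m$ differentiations in each monomial, whose coefficients are smooth functions of $(B(x),v)$. In particular, $I^\eps:=\sum_{m=0}^N\eps^mI_m$ satisfies $(I^\eps)'=O(\eps^N)$.
\item[(iii)] If $B$ is smooth, then for each $N$ there is a change of variables, smooth in $\eps$ and equal to the identity at $\eps=0$, after which \eqref{eq:slow} is given by
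\[
 \eps^{-1}fR+Y_\eps+O(\eps^N)
\]
and $I^\eps$ is gyro-invariant up to $O(\eps^N)$. Here $Y_\eps$ is gyro-invariant and smooth in $\eps$, and $Y_0$ projects to \eqref{eq:limit}. If a function $\alpha(x)$ satisfies $B\cdot\nabla\alpha=0$, then at $w=0$
\begin{equation}\label{eq:drift}
 Y_\eps\alpha=\eps\,\frac{b\times\nabla f}{2f^2}\cdot\nabla\alpha+O(\eps^2).
\end{equation}
\end{enumerate}
\end{lemma}

Now let $S$ be a ridge. By (R1), $S$ lies in a regular level set of $B\cdot\nabla f$ and is transverse to $B$. Hence $S$, property (R2) and the map $P$ persist under perturbations that are $C^2$-small on a large ball and smooth near $S$. The inequality in (R3) persists near the ends of the arcs by concavity, and elsewhere by compactness. So the ridge persists, and any given point of $\mathcal T$ remains in its region.

Let $\beta:=\iota_B\mathrm{vol}=dA$. Choose coordinates $(h,\alpha)$ on $S$, with $h=f|_S$ and $\alpha\in\T=\R/2\pi\mathbb Z$, such that $\beta|_S=\varpi\,dh\wedge d\alpha$ with $\varpi>0$. At the points of $S$ we have
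\begin{equation}\label{eq:iota}
 \iota_{\partial_\alpha}\beta=-\varpi\,df
\end{equation}
as forms on $\R^3$, since both sides annihilate $B$ and they agree on $TS$. We write $J^{-1}:=\{1/h:h\in J\}$ and define the flux function
\begin{equation}\label{eq:flux}
 \Psi(\lambda):=\oint_{\gamma_{1/\lambda}}A,\qquad\text{so that}\qquad \Psi'(1/h)=-h^2\int_\T\varpi(h,\alpha)\,d\alpha .
\end{equation}

Extend $h$ and $\alpha$ to a neighborhood of $S$ as constants along field lines. By (R1) and the Morse lemma with parameters, $f=h(1-\xi^2)$ for a smooth function $\xi$ with $g:=b\cdot\nabla\xi>0$. Put $p_0:=w+\xi$ and $q_0:=w-\xi$. Then \eqref{eq:limit} reads $h'=\alpha'=0$ and
\begin{equation}\label{eq:pq}
 p_0'=g\Big(1-\frac{\xi q_0}{1-\xi^2}\Big)p_0,\qquad
 q_0'=-g\Big(1+\frac{\xi p_0}{1-\xi^2}\Big)q_0,
\end{equation}
and moreover
\begin{equation}\label{eq:hI}
 hI_0=1-\frac{p_0q_0}{1-\xi^2}.
\end{equation}
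Thus $\{p_0=q_0=0\}$ is a manifold of equilibria with one stable and one unstable normal direction.

We pass to the variables of Lemma~\ref{lem:gc}(iii), for a large $N$ to be fixed later. The normal linearization of \eqref{eq:pq} is invertible. We can therefore solve the invariance equation order by order in $\eps$, and obtain a graph $(p_0,q_0)=\eps\,m_\eps(h,\alpha)$ to which $Y_\eps$ is tangent up to $O(\eps^N)$. Set $(p,q):=(p_0,q_0)-\eps m_\eps$. Let $\lambda=I^\eps+O(\eps^N)$ be the gyro-average of $I^\eps$ in these variables. By \eqref{eq:hI}, we may use $\lambda$ in place of $h$, and $(p,q,\lambda,\alpha,\phi)$ are coordinates on the box
\[
 \mathcal Q:=\{|p|\le r,\ |q|\le r,\ \dist(\lambda,J^{-1})\le r\}
\]
if $r$ is small. Write $d:=|p|+|q|$. While a solution of \eqref{eq:slow} stays in $\mathcal Q$, it satisfies $|\lambda(s)-\lambda(0)|\le C\eps^N(1+s)$ and, by Taylor expansion at $\eps=0$ and at $d=0$,
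\begin{equation}\label{eq:box}
\begin{aligned}
 p'&=\kappa_1p+O(\eps d+\eps^N),& \alpha'&=\eps\,\omega_\eps(\lambda,\alpha)+O(\eps d+\eps^N),\\
 q'&=-\kappa_2q+O(\eps d+\eps^N),& \eps\phi'&=F_\eps(\lambda,\alpha)+O(d+\eps^N).
\end{aligned}
\end{equation}
Here $\kappa_1,\kappa_2\ge c$, the functions $\omega_\eps$ and $F_\eps$ are smooth in all variables including $\eps$, and $F_0=1/\lambda$. The drift $V:=b\times\nabla f/(2f^2)$ satisfies $\iota_V\beta=-df/(2f)$ on $S$. So \eqref{eq:drift} and \eqref{eq:iota} give $\omega_0=1/(2h\varpi)>0$, with $h=1/\lambda$. Define
\begin{equation}\label{eq:Theta}
 \Theta_\eps(\lambda):=\int_\T\frac{F_\eps}{\omega_\eps}\,d\alpha .
 \qquad\text{By \eqref{eq:flux},}\qquad \Theta_0=-2\Psi'.
\end{equation}
The following lemma shows that $\eps^{-2}\Theta_\eps$ is the gyrophase gained in each turn around the ridge, with an error that does not grow with the number of turns.

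\begin{lemma}\label{lem:wait}
Let $T:=\eps^{-N/2}$. Consider a solution starting in $\mathcal Q$ with $|p|<r$ and $\dist(\lambda,J^{-1})\le r/2$. Let $\tau$ be the first time at which $|p|=r$, and put $\tau=T$ if there is no such time before $T$. For small $\eps$, the solution stays in $\mathcal Q$ on $[0,\tau]$, and $\tau$ depends continuously on the initial point. The increments $[\alpha]$ and $[\phi]$ of real lifts of the angles over $[0,\tau]$ satisfy
\begin{gather}
 |q(\tau)|\le re^{-c\tau}+C\eps,\qquad c\eps\tau-C\le[\alpha]\le C\eps\tau+C,\label{eq:wait1}\\
 \eps^2[\phi]=\frac{[\alpha]}{2\pi}\,\Theta_\eps(\lambda(0))+O(1).\label{eq:wait2}
\end{gather}
If $|p(0)|\ge\rho$ for a fixed $\rho>0$, then $p$ keeps its sign and $\tau$ is bounded as $\eps\to0$.
\end{lemma}

\begin{proof}
By \eqref{eq:box}, the flow points strictly inward on $|q|=r$ and strictly outward on $|p|=r$. Also, $\lambda$ changes by $O(\eps^{N/2})$ up to time $T$. This gives the first two assertions. The bound for $q(\tau)$ and the last assertion follow from $|q|'\le-c|q|+C\eps$ and $|p|'\ge c|p|-C\eps$. Almost everywhere we also have $(|p|-|q|)'\ge cd-C\eps^N$, whence
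\[
 \int_0^\tau d\,ds\le C+C\eps^N\tau\le C .
\]
The bounds for $[\alpha]$ now follow from \eqref{eq:box}. Finally, let $G(\alpha)$ be a primitive of $(F_\eps/\omega_\eps)(\lambda(0),\alpha)$. Then
\[
 \big(\eps^2\phi-G(\alpha)\big)'=O\big(\eps d+\eps^N(1+s)\big),
\]
and the integral of this quantity is bounded because $\eps^NT^2=1$. Since $G(\alpha)-\alpha\,\Theta_\eps(\lambda(0))/2\pi$ is periodic, we obtain \eqref{eq:wait2}.
\end{proof}

\section{Construction of the perturbed field}\label{sec:field}

Let $B_0$ and $k$ be as in Theorem~\ref{thm:Ck}, and set
\[
 M:=k+1,\qquad N:=4M+4 .
\]
We make three successive perturbations, each compactly supported and as small as we wish in $C^k$. The first two are smooth and put the field in general position. At every stage, $B$ denotes the current field.

\subsubsection*{Step 1: Twist}
We first arrange that
\begin{equation}\label{eq:twist}
 (\Psi'',\Psi''')\neq(0,0)\quad\text{on }J^{-1}.
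\end{equation}
Consider the family $B+t\curl a$, with $a$ compactly supported, and let $Z$ be the velocity of the curve $\gamma_h$ with respect to $t$ at $t=0$. Since $f=h$ on $\gamma_h$, we have $df(Z)=-b\cdot\curl a$. By \eqref{eq:iota},
\[
 \partial_t\Psi(1/h)\big|_{t=0}=\oint_{\gamma_h}a+\int_\T\beta(Z,\partial_\alpha)\,d\alpha
 =\oint_{\gamma_h}a-\int_\T(b\cdot\curl a)\,\varpi\,d\alpha .
\]
Take $a=\chi(f)\,b\times\nabla f$ near $S$. The right-hand side becomes
\[
 C_0(h)\chi(h)-C_1(h)\chi'(h),\qquad C_1(h)=\int_\T|\nabla f|^2\varpi\,d\alpha>0,
\]
with $C_0$ smooth. By solving a linear ODE for $\chi$, we can make it equal to any smooth function on $J$. We choose a two-parameter family whose variations of $\Psi$ are $\lambda^2$ and $\lambda^3$. Then $(\Psi'',\Psi''')$ is a submersion with respect to the parameters. As $J^{-1}$ is one-dimensional, Sard's theorem gives \eqref{eq:twist} for almost all small values of the parameters.

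Since $\Theta_\eps\to-2\Psi'$ in $C^2$, on each short interval near $J^{-1}$ one of $|\Theta_\eps'|$, $|\Theta_\eps''|$ is bounded below by $c$. Taking a first or a second difference, we conclude that for small $\eps$ and $\delta$
\begin{equation}\label{eq:osc}
 \text{the oscillation of $\Theta_\eps$ on $[\lambda,\lambda+\delta]$ is at least $c\delta^2$, for all }\lambda\in J^{-1}.
\end{equation}
The remaining perturbations are supported away from $S$, so they do not affect \eqref{eq:osc}.

\subsubsection*{Step 2: Links}
Set $\Delta:=f\circ P-f$. A \emph{link} at height $h$ is the arc of field line from $y$ to $P(y)$, where $y\in\gamma_h$ satisfies $\Delta(y)=0$ and $\partial_\alpha\Delta(y)\neq0$. By (R3), $f<h$ in the interior of a link. Each link therefore carries a heteroclinic orbit of \eqref{eq:limit}, with $0<w<1$. We now arrange that there are at least two links at every height $h\in J$.

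Use flow-box coordinates $(y,t)\in S\times[0,t_0]$ for $B$, with $t_0$ small. Replace $\beta$ by $\beta+d(G(y)\chi(t)\,dt)$, where $G$ and $\chi$ have compact support in the interiors of $S$ and $[0,t_0]$, and $\int\chi=1$. The new field lines are the integral curves of $\partial_t+\chi(t)X_G$, where $X_G$ is the Hamiltonian field of $G$ for $\beta|_S$. So $P$ is precomposed with the time-one map of $X_G$, and the first variation of $\Delta$ is
\[
 X_G(f\circ P)=-X_{f\circ P}\,G .
\]
Since $d(f\circ P)\neq0$, we can prescribe the $2$-jet of this variation at any point. By compactness, there is a finite-dimensional family of functions $G$ for which $(\Delta,\partial_\alpha\Delta,\partial_\alpha^2\Delta)$ is a submersion with respect to the parameters over $\{h\in J\}$. As $\dim S=2$, for almost all small parameters these three functions have no common zero there.

In particular, $\Delta$ does not vanish identically on $\gamma_h$. The form $\beta$ vanishes on the ribbon of field lines from $\gamma_h$ to $P(\gamma_h)$, so $\oint_{P(\gamma_h)}A=\oint_{\gamma_h}A$. If $\Delta$ did not take both signs on $\gamma_h$, the embedded loop $P(\gamma_h)$ would lie on one side of $\gamma_h$. The flux through the part of $S$ between them would then be nonzero, a contradiction. Hence $\Delta$ changes sign at least twice on $\gamma_h$. Its zeros have order at most two, so these sign changes occur at simple zeros, as required.

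\subsubsection*{Step 3: A jump in the magnetic moment}
The last perturbation is based on the following computation.

\begin{lemma}\label{lem:jump}
Let $\nu$ be a unit vector, let $E\perp\nu$ be a nonzero vector, and put $\ell(x):=\nu\cdot(x-x_*)$. Let $B^+:=B+\sigma\ell^ME$, where $B$ is smooth and nonzero. On the plane $\ell=0$,
\[
 I^\eps[B^+]-I^\eps[B]=\sigma\eps^MK(x,v)+O(\eps^{M+1}),
\]
where $K$ is a smooth function of $(B(x),\nu,E,v)$. If $\nu=b(x)$, then $K(x,\cdot)$ takes both signs on each circle $\{v\cdot b=w\}$ with $0<w<1$.
\end{lemma}

\begin{proof}
By the structure of the coefficients in Lemma~\ref{lem:gc}(ii), for $0\le m\le M$ we have
\[
 I_m[B^+]-I_m[B]=\sigma\ell^{M-m}K_m+O(\ell^{M-m+1}),
\]
where $K_m$ is a rotation-invariant function of $(B(x),\nu,E,v)$ that is linear in $E$. This gives the formula, with $K:=K_M$. Subtract the relations \eqref{eq:rec} for the two fields and compare the terms of order $\ell^{M-m-1}$. On the plane, this yields
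\[
 fRK_{m+1}=-(M-m)(v\cdot\nu)K_m\qquad(0\le m<M).
\]
Now let $\nu=b(x)$. Linearity in $E$ and invariance under rotations about $b$ show that each $K_m$ is a linear combination of $\cos\phi$ and $\sin\phi$ on the circle $\{v\cdot b=w\}$. Differentiating $I_0$ gives $K_0=-2w\,(v\cdot E)/f^2$, which is not identically zero there. As $v\cdot\nu=w\neq0$, the recursion shows that the same is true of every $K_m$. So $K_M$ takes both signs.
\end{proof}

\subsubsection*{Step 4: Placing the jumps}
Given a link at height $h$, pick an interior point $x_*$ of it. Set $\nu:=b(x_*)$ and $\Pi:=\{\ell=0\}$, and take a unit vector $e\perp\nu$ and $E:=\nu\times e$. The link continues smoothly to nearby heights $h'$, and the continuation crosses $\Pi$ near $x_*$. At the crossing point, consider the circle of unit vectors with $v\cdot b=\sqrt{1-f/h'}$. If $h'$ is close to $h$, then
\begin{equation}\label{eq:good}
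 v\cdot\nu>0\ \text{ on this circle, and $K$ takes both signs on it.}
\end{equation}
By Step~2 and compactness, we can divide $J$ into finitely many closed intervals $J_i$, on each of which there are two disjoint smooth families of links satisfying \eqref{eq:good}. We select one family on each $J_i$, in such a way that consecutive families have different links at the common endpoint. The selected families sweep out ribbons that are pairwise disjoint away from $S$.

Let $\nu_i,e_i,\ell_i,\Pi_i$ be the data of the $i$-th family, and let $\Gamma_i\subset\Pi_i$ be its arc of crossing points. Choose pairwise disjoint compact neighborhoods $\mathcal N_i$ of the $\Gamma_i$. We take $\mathcal N_i$ so small that it misses $S$ and the other ribbons, and that the $i$-th ribbon meets $\mathcal N_i\cap\Pi_i$ only in $\Gamma_i$. Let $\Xi_i$ be a smooth function supported in $\mathcal N_i$ and equal to $e_i\cdot x$ near $\Gamma_i$. Our final field is
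\begin{equation}\label{eq:final}
 B+\sigma\sum_i\max\{\ell_i,0\}^M\,\nu_i\times\nabla\Xi_i .
\end{equation}
Each added term is a cross product of two gradients, so it is divergence-free, and it is of class $C^k$. We fix $\sigma>0$ so small that the ridge and the families of links persist with all the properties above.

From now on $B$ denotes the field \eqref{eq:final}, and the links, the arcs $\Gamma_i$ and the function $\Delta$ are those of this field. By compactness there is $c_0>0$ such that, on each of the circles in \eqref{eq:good},
\begin{equation}\label{eq:c0}
 \max\sigma K\ge c_0,\qquad \min\sigma K\le-c_0 .
\end{equation}
The field is smooth off the set $\mathcal Z:=\bigcup_i(\mathcal N_i\cap\Pi_i)$. The function $I^\eps$ is defined there and satisfies $(I^\eps)'=O(\eps^N)$. When a particle crosses $\Pi_i$ near $\Gamma_i$, the value of $I^\eps$ jumps as described by Lemma~\ref{lem:jump}.

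Finally, we fix a single gyrophase $\phi$ near the union of $S$ and the ribbons. On $S$, the field $\nabla f/|\nabla f|$ is a unit section of $b^\perp$. It extends over each ribbon, because a ribbon is a rectangle attached along two opposite sides. We extend it to a neighborhood, regularize it, and measure $\phi$ from it.

\section{Trajectories across the region of the ridge}\label{sec:orbits}

We now prove Theorem~\ref{thm:Ck} for the field \eqref{eq:final}. Pick points $x_\tin\in U_0\cap\mathcal T$ and $x_\tout\in U_1\cap\mathcal T$. Let $(h_\tin,\alpha_\tin)$ and $(h_\tout,\alpha_\tout)$ be endpoints of maximal height of the arcs that contain them. By (R3), $x_\tin$ lies on a solution of \eqref{eq:limit} that converges to the first endpoint as $s\to+\infty$. Likewise, $x_\tout$ lies on a solution that converges to the second as $s\to-\infty$.

We choose constants $r,\rho_1,\rho,\eps$ in this order, each small in terms of the previous ones. In particular, the projection of $\mathcal Q$ to $\R^3$ misses $x_\tin$, $x_\tout$ and the sets $\mathcal N_i$. The first of the two solutions above enters the box along $p_0=0$, with $q_0$ of some sign $\varsigma_\tin$. The second leaves along $q_0=0$, with $p_0$ of some sign $\varsigma_\tout$. Set
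\[
 \delta:=\tfrac14c_0\eps^M,\qquad n:=\lceil\eps^{-2M-1/2}\rceil,
\]
and recall that $T=\eps^{-2M-2}$. The number $\delta$ will be the step in $\lambda$, and $n$ the number of turns around the ridge between two excursions. The terms $o(1)$ below refer to $\eps\to0$. All estimates are uniform in the index $j$, because the families of links are compact.

\subsubsection*{Step 1: Windows}
Choose heights $h_0=h_\tin,h_1,\dots,h_L=h_\tout$ in $J$ with
\[
 |1/h_{j+1}-1/h_j|\le\delta,\qquad 1\le L\le C\eps^{-M}.
\]
By \eqref{eq:osc}, there are intervals $\mathcal A_j\subset[1/h_j,1/h_j+\delta]$ at whose endpoints the values of $\Theta_\eps$ differ by at least $c\delta^2$.

For $1\le j\le L$, choose $i=i(j)$ with $h_j\in J_i$, and call the link of that family at height $h_j$ the $j$-th link. It starts at a point $(h_j,\alpha_j)$. Let $\mathcal K_j(\phi)$ be the restriction of $\sigma K$ to its circle \eqref{eq:good}. By \eqref{eq:c0}, there is an interval $\mathcal F_j\subset[0,4\pi]$ such that $\mathcal K_j\ge c_0$ at one endpoint and $\mathcal K_j\le-c_0$ at the other.

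For $x\in\Pi_i$ near $\Gamma_i$, let $h^+(x)$ and $h^-(x)$ be the heights at which the field line through $x$ first meets $S$ in the forward and backward directions. These are coordinates on $\Pi_i$ near $\Gamma_i$, because $\partial_\alpha\Delta\neq0$ at the links. On $\Pi_i$, let $\lambda$ denote the limit of $I^\eps$ from the side $\ell_i>0$. Since $\partial_wI_0\neq0$ for $w>0$, the functions $(h^+,h^-,\lambda,\phi)$ are coordinates on $\Pi_i\times\mathbb S^2$ near the circles \eqref{eq:good}. In these coordinates we define the windows
\[
 W_j:=\{|h^+-h_j|\le\rho,\ |h^--h_j|\le\rho,\ \lambda\in\mathcal A_j,\ \phi\in\mathcal F_j\},\qquad 1\le j\le L.
\]
The initial window is the two-dimensional subset of $\mathcal Q$ given by
\[
 W_0:=\{|p|\le\rho,\ q=\varsigma_\tin r/2,\ \lambda\in\mathcal A_0,\ \alpha=\alpha_\tin,\ \phi=0\}.
\]
By Lemma~\ref{lem:gc}(i), every solution through $W_0$ was in $U_0$ a bounded time earlier. We call $h^+$ the \emph{unstable variable} of $W_j$, and $p$ that of $W_0$. The two faces on which this variable is extreme are the \emph{unstable faces}.

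\subsubsection*{Step 2: From one window to the next}
Let $j\ge1$. The heteroclinic orbit on the $j$-th link converges to the ridge along $\{p_0=0,\ q_0>0\}$. Fix a time $s_0$, independent of $j$, at which it has $0<q_0<r/2$. For small $\rho$ and $\eps$, every solution starting in $W_j$ is in the interior of $\mathcal Q$ at time $s_0$, with $q\ge c$. It has not met $\mathcal Z$ again by then, owing to \eqref{eq:good} and the choice of the $\mathcal N_i$. By \eqref{eq:hI}, for solutions starting on the two unstable faces, $p(s_0)$ has opposite signs and is bounded away from zero. For $j=0$ this last property holds with $s_0=0$. We apply Lemma~\ref{lem:wait} from time $s_0$, with a continuous and uniformly bounded lift of $\alpha(s_0)$.

Define the target $(\varsigma,\alpha^*)$ as $(+,\alpha_{j+1})$ if $j<L$, and as $(\varsigma_\tout,\alpha_\tout)$ if $j=L$, with $\alpha^*\in[0,2\pi)$. Let $O_j\subset W_j$ be the relatively open set of points for which $\tau<T$ and the exit from $\mathcal Q$ occurs through $p=\varsigma r$. On $O_j$, let $\tilde\alpha$ be the lifted angle at the exit. Set
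\[
 D_j:=\{\zeta\in O_j:|\tilde\alpha-\alpha^*-2\pi n|\le\rho_1\}.
\]
Let $u_j:W_j\to[-1,1]$ be the truncation of $(\tilde\alpha-\alpha^*-2\pi n)/\rho_1$ to $[-1,1]$ on $O_j$, and put $u_j:=1$ off $O_j$.

The function $u_j$ is continuous. Indeed, it is continuous on $O_j$, and it equals $1$ on the open set of points that exit through the opposite face before time $T$. By \eqref{eq:wait1} and the fact that $\eps T\gg n$, it also equals $1$ on the open set $\{\tau>T/2\}$. These three sets cover $W_j$. By \eqref{eq:wait1} again,
\begin{equation}\label{eq:time}
 cn/\eps\le\tau\le Cn/\eps<T/2\qquad\text{on }D_j,
\end{equation}
so $D_j$ is compact. The last assertion of Lemma~\ref{lem:wait} shows that
\begin{equation}\label{eq:faces}
 u_j=1\ \text{ on one unstable face of $W_j$, and }\ u_j=-1\ \text{ on the other.}
\end{equation}

For $\zeta\in D_j$, the exit point has $p=\varsigma r$, $q=O(\eps)$, $\lambda=1/h_j+o(1)$ and $\alpha=\alpha^*+\rho_1u_j(\zeta)$. It is therefore $o(1)$-close to the unstable orbit of \eqref{eq:limit} that issues from the ridge point with this height and angle.

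Suppose now that $j<L$. By Lemma~\ref{lem:gc}(i), the solution then stays close to the $(j+1)$-th link. By \eqref{eq:good}, its next encounter with $\mathcal Z$ is a transverse crossing of $\Pi_{i(j+1)}$, within a bounded time. Let $(H_j^+,H_j^-,\Lambda_j,\Phi_j)$ be the coordinates of the crossing point, where $\Phi_j\in\R$ is obtained by continuing the gyrophase along the solution from its value in $W_j$. These are continuous functions on $D_j$, and
\begin{align}
 H_j^+&=h_{j+1}+\Delta(h_{j+1},\alpha_{j+1}+\rho_1u_j)+o(1),& H_j^-&=h_{j+1}+o(1),\label{eq:H}\\
 \eps^2\Phi_j&=n\,\Theta_\eps(\lambda)+\mathcal E_j,& |\mathcal E_j|&\le C,\label{eq:Phi}\\
 \Lambda_j&=\lambda+\eps^M\big(\mathcal K_{j+1}(\Phi_j)+\mathcal E_j'\big),& |\mathcal E_j'|&\le c_0/4,\label{eq:Lam}
\end{align}
where $\lambda$ is the coordinate of $\zeta$. The relations \eqref{eq:H} express that the particle follows a field line. For \eqref{eq:Phi}, apply \eqref{eq:wait2} with $[\alpha]=2\pi n+O(1)$ and $\lambda(s_0)=\lambda+O(\eps^N)$. The two bounded time intervals before and after the wait add only $O(1/\eps)$ to the gyrophase. For \eqref{eq:Lam}, note that $I^\eps$ changes by $O(\eps^NT)=o(\eps^M)$ before the crossing. It then jumps according to Lemma~\ref{lem:jump}, at a point $(x,w)$ within $C\rho_1+o(1)$ of that of the link. Thus $|\mathcal E_j'|\le C\rho_1+o(1)$.

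We extend these functions to the whole window. By the Tietze theorem, $H_j^--h_{j+1}$, $\mathcal E_j$ and $\mathcal E'_j$ extend continuously to $W_j$ with the same bounds. For $H_j^+$, recall that $\alpha_{j+1}$ is a simple zero of $\Delta(h_{j+1},\cdot)$, and let $\varsigma_j$ be the sign of $\partial_\alpha\Delta$ there. We take $\rho$ so small that
\[
 \pm\varsigma_j\,\Delta(h_{j+1},\alpha_{j+1}\pm\rho_1)\ge3\rho .
\]
Define $\widehat H_j$ on $D_j$ as the truncation of $H_j^+-h_{j+1}$ to $[-2\rho,2\rho]$, and on $\{|u_j|=1\}$ as $2\rho\,\varsigma_ju_j$. These two closed sets cover $W_j$, and by \eqref{eq:H} the definitions agree on their intersection. So $\widehat H_j$ is continuous, and
\begin{equation}\label{eq:true}
 |\widehat H_j(\zeta)|\le\rho\quad\Longrightarrow\quad \zeta\in D_j\ \text{ and }\ \widehat H_j(\zeta)=H_j^+(\zeta)-h_{j+1}.
\end{equation}

\subsubsection*{Step 3: Matching}
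We use the Poincar\'e--Miranda theorem \cite{Kul}: a continuous map from a product of $m$ compact intervals to $\R^m$ has a zero if, for every $i$, its $i$-th component has opposite signs on the two faces where the $i$-th variable is extreme.

Our unknowns are points $\zeta_j\in W_j$ for $0\le j\le L$, with coordinates $(p,\lambda_0)$ for $j=0$ and $(h_j^+,h_j^-,\lambda_j,\phi_j)$ for $j\ge1$. We fix $\lambda_L$ at any point of $\mathcal A_L$, which leaves $4L+1$ real unknowns. Let $m_j$ be an integer such that $2\pi\eps^2m_j$ is within $2\pi\eps^2$ of the mean of the values of $n\Theta_\eps$ at the two endpoints of $\mathcal A_j$. For $0\le j<L$ we impose
\begin{align}
 \widehat H_j(\zeta_j)-(h_{j+1}^+-h_{j+1})&=0,\label{eq:m1}\\
 h_{j+1}^--H_j^-(\zeta_j)&=0,\label{eq:m2}\\
 n\Theta_\eps(\lambda_j)+\mathcal E_j(\zeta_j)-\eps^2(\phi_{j+1}+2\pi m_j)&=0,\label{eq:m3}\\
 \mathcal K_{j+1}(\phi_{j+1})+\mathcal E_j'(\zeta_j)-\eps^{-M}(\lambda_{j+1}-\lambda_j)&=0,\label{eq:m4}
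\end{align}
and we add the equation $u_L(\zeta_L)=0$. Each equation is paired with a different unknown.
\begin{itemize}
\item Equation \eqref{eq:m1} is paired with the unstable variable of $\zeta_j$. By \eqref{eq:faces}, $\widehat H_j$ takes the values $2\rho$ and $-2\rho$ on the two faces, while $|h^+_{j+1}-h_{j+1}|\le\rho$.
\item Equation \eqref{eq:m2} is paired with $h^-_{j+1}$, using $|H_j^--h_{j+1}|<\rho$.
\item Equation \eqref{eq:m3} is paired with $\lambda_j$. At the endpoints of $\mathcal A_j$, the quantity $n\Theta_\eps-2\pi\eps^2m_j$ has opposite signs and size at least $cn\delta^2\ge c\eps^{-1/2}$. The other terms are bounded.
\item Equation \eqref{eq:m4} is paired with $\phi_{j+1}$. At the endpoints of $\mathcal F_{j+1}$ the first term has opposite signs and size at least $c_0$. The other two are bounded by $c_0/4$ and by $2\delta\eps^{-M}=c_0/2$.
\item The equation $u_L=0$ is paired with $h_L^+$, by \eqref{eq:faces}.
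\end{itemize}
Hence the system has a solution.

For this solution, \eqref{eq:m1} and \eqref{eq:true} give $\zeta_j\in D_j$ and $H_j^+(\zeta_j)=h_{j+1}^+$. In particular, the extended functions take their original values at $\zeta_j$. Then \eqref{eq:m2} gives $H_j^-(\zeta_j)=h_{j+1}^-$. Equations \eqref{eq:m3} and \eqref{eq:Phi} give $\Phi_j(\zeta_j)=\phi_{j+1}+2\pi m_j$, and \eqref{eq:m4} and \eqref{eq:Lam} give $\Lambda_j(\zeta_j)=\lambda_{j+1}$. In other words, the trajectory of $\zeta_j$ passes through $\zeta_{j+1}$, so all these points lie on a single solution of \eqref{eq:slow}.

This solution comes from $U_0$, since $\zeta_0\in W_0$. As $u_L(\zeta_L)=0$, it leaves $\mathcal Q$ for the last time within $o(1)$ of the orbit of \eqref{eq:limit} that leads to $x_\tout$. By Lemma~\ref{lem:gc}(i), it reaches $U_1$ a bounded time later. By \eqref{eq:time}, the total duration in the original time $t=s/\eps$ is at most
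\[
 C(L+1)\,n\,\eps^{-2}\le C\eps^{-3M-5/2}\le\eps^{-3k-6}
\]
for small $\eps$. Theorem~\ref{thm:Ck} is proved.

\section{Generic smooth fields}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Let $U_0,U_1$ be balls from a countable basis of $\R^3$ and let $m\ge1$. Let $\mathscr O\subset\mathscr B$ be the set of fields that have a ridge whose region meets both balls. This set is open, as explained in Section~\ref{sec:ridge}. Let $\mathscr L_m\subset\mathscr B$ be the set of fields for which there is $\eta<1/m$ such that, for every $\eps\in[e^{-1/\eta},\eta]$, some solution with speed $\eps$ goes from $U_0$ to $U_1$.

The existence of such a solution for a given speed persists under small changes of the speed and under changes of the field that are $C^1$-small on a large ball. Since the interval of speeds is compact, the condition defining $\mathscr L_m$ is stable under such changes of the field. In particular, $\mathscr L_m$ is open.

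Now let $B_0\in\mathscr O$ and $k\ge2$, and take $B$ as in Theorem~\ref{thm:Ck}. If $B$ is close enough to $B_0$, the region of its ridge still meets $U_0$ and $U_1$. So $B$ satisfies the condition defining $\mathscr L_m$, for any small $\eta$. Fix such an $\eta$ and mollify $B-B_0$. This produces smooth divergence-free fields that converge to $B$ in $C^k$, and they eventually belong to $\mathscr L_m$. As $k$ is arbitrary, $B_0$ lies in the closure of $\mathscr L_m$.

Therefore $\mathscr O\setminus\mathscr L_m$ is nowhere dense. We let $\mathscr G$ be the complement of the union of these countably many sets, over all $U_0$, $U_1$ and $m$. The region of a ridge is open, so any open set that meets it contains a ball of the basis that meets it. The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tokamak}]
Near each curve of maxima, the zero set of $B_0\cdot\nabla|B_0|$ is a smooth surface transverse to $B_0$, and hence to the tori. It meets each nearby torus in one closed curve, which by compactness is the curve of maxima of that torus. So these curves form a smooth annulus. Let $S$ be its part over a compact subinterval of $(0,1)$, and choose this subinterval and $J$ so that $h([t_1,t_2])\subset\operatorname{int}J$ and $J\subset\operatorname{int}f(S)$.

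Properties (R1) and (R2) hold by hypothesis. The return map restricts to an orientation-preserving diffeomorphism of each $\gamma_h$, and $f<h$ on the rest of the corresponding torus, so (R3) holds too. By compactness, for every $B$ near $B_0$ the region of the perturbed ridge contains all points of $\{t_1\le\psi\le t_2\}$ that are not on that ridge. It therefore meets every nonempty open subset of this shell, and Theorem~\ref{thm:generic} applies.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:gc}}\label{sec:app}

Write $\langle\cdot\rangle$ for the average over the flow of $R$. Let $\mathcal I$ be the inverse of the Lie derivative along $R$, acting on functions or vector fields of zero average.

For (i), observe that $x+\eps\,v\times B/f^2$ has derivative $wb+O(\eps)$. Moreover $w'=v\cdot Db\,v$, and since $\Div B=0$,
\[
 \langle w'\rangle=\tfrac12(1-w^2)\Div b=-\tfrac12(1-w^2)\,b\cdot\nabla\log f .
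\]
The function $w-\eps f^{-1}\mathcal I(w'-\langle w'\rangle)$ has derivative $\langle w'\rangle+O(\eps)$. Gronwall's inequality gives (i), and only two derivatives of $B$ have been used.

For (iii), let $W$ be a vector field of zero average. Since $Rf=0$, the equation $[X_0,Z]=W$ is solved by
\[
 Z=f^{-1}\mathcal IW+f^{-2}\big((\mathcal I^2W)f\big)R .
\]
Pulling back $X_0+\eps X_1$ successively by the time-one maps of suitable fields $\eps^mZ_m$ of this form, we make each coefficient of its expansion in $\eps$ gyro-invariant. This gives the normal form, with $Y_0=\langle X_1\rangle$. If $B\cdot\nabla\alpha=0$, the transformed function is $\alpha+\eps\,v\cdot Q+O(\eps^2)$, where $Q:=b\times\nabla\alpha/f$. Hence $Y_\eps\alpha=\eps\langle v\cdot DQ\,v\rangle+O(\eps^2)$. At $w=0$,
\[
 2\langle v\cdot DQ\,v\rangle=\Div Q+Q\cdot(b\cdot\nabla)b=f^{-2}(b\times\nabla f)\cdot\nabla\alpha,
\]
because the part of $\curl b$ orthogonal to $b$ is $b\times(b\cdot\nabla)b$. This is \eqref{eq:drift}.

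For (ii), carry out the normalization to all orders. The images of the orbits of $R$ under the resulting formal change of variables form a family of formal loops, one through each point. The flow permutes these loops. It also preserves the integral over a closed loop of $\vartheta:=\eps\,v\cdot dx+A$, since the vector field of \eqref{eq:slow} lies in the kernel of $d\vartheta$. The integral of $\vartheta$ over the loop through $(x,v)$ is thus a formal first integral. It is gyro-invariant in the new variables, which gives the remaining claim in (iii).

To leading order the loop is a Larmor circle. The term $\eps\,v\cdot dx$ contributes $2\pi\eps^2I_0$, and the magnetic flux contributes $-\pi\eps^2I_0$. We may therefore write the integral as $\pi\eps^2\sum_m\eps^mI_m$, and its conservation is \eqref{eq:rec}.

Each step of this construction is local in $x$ and commutes with rotations. It produces polynomials in the derivatives of $B$ with coefficients smooth in $(B(x),v)$; for the flux this follows from Taylor's formula. The construction also commutes with a simultaneous dilation of $x$, $s$ and $\eps$. This forces each monomial of $I_m$ to contain exactly $m$ differentiations.

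\end{document}
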